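\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tf}{\operatorname{tf}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}

\title{Einstein Fillings with Arbitrary Conformal Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the Dirichlet problem for Einstein metrics on a compact manifold of dimension at least four, with the boundary at finite distance. We prove that every conformal class on the boundary is induced by a smooth Einstein metric with any prescribed Einstein constant. The induced metric can be taken uniformly close to any chosen representative. No hypothesis on the topology or on the boundary metric is needed, in contrast with the Poincar\'e--Einstein case. The proof splits the boundary data by frequency. High frequencies are realized by a boundary layer of linearized solutions, and low frequencies by corrugating the boundary.
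\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact connected smooth manifold of dimension $n+1\geq4$ with non-empty boundary $\Sigma$, and fix $\lambda\in\R$. An \emph{Einstein metric on $M$} is a Riemannian metric $g$, smooth up to $\Sigma$, with $\Ric(g)=\lambda g$. Its Dirichlet datum is the induced metric $g^T$ on $\Sigma$, and its Neumann datum is the second fundamental form $A$. The pairs $(g^T,A)$ form the \emph{Dirichlet-to-Neumann relation} of $M$. We write $H$ for the mean curvature.

If $\lambda=-n$ and the boundary is moved to infinity, one obtains Poincar\'e--Einstein metrics, whose Dirichlet datum is a conformal class. The linearization of the corresponding relation was computed by Graham [Gr] on the hyperbolic ball and studied by Wang [Wa] on a general manifold. Wang has to assume that fillings exist, because the underlying question is unresolved in general: \emph{which conformal classes on $\Sigma$ are filled by an Einstein metric on $M$?} We answer this question completely when the boundary is at finite distance.

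\begin{theorem}\label{main}
Let $M$ be a compact connected manifold of dimension $n+1\ge4$ with non-empty boundary $\Sigma$. Let $\gamma$ be a smooth Riemannian metric on $\Sigma$, let $\lambda\in\R$ and let $\varepsilon>0$. Then there are a smooth Riemannian metric $g$ on $M$ and a function $u\in C^\infty(\Sigma)$ with
$$\Ric(g)=\lambda g,\qquad g^T=e^{2u}\gamma,\qquad \sup_\Sigma|u|<\varepsilon .$$
\end{theorem}

\begin{corollary}
Let $n\geq3$ and $\lambda\in\R$. A closed conformal $n$-manifold bounds a compact Einstein manifold with constant $\lambda$ if and only if it bounds a compact manifold. In particular, every closed conformal three-manifold bounds a compact Ricci-flat four-manifold.
\end{corollary}

At infinity the picture is different. Fillings exist near a nondegenerate filling [GL], [Le], and on a collar for every conformal class [GS]. Classes of positive Yamabe type on $S^3$ are filled on the four-ball, by the recent papers [Lo], [MWYZ], which follow the approach of [An2], [CG]. On the other hand, Gursky and Han [GH] found classes on $S^7$ with no Poincar\'e--Einstein filling on the ball. By Theorem \ref{main}, these classes do bound Einstein metrics on the closed ball.

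At finite distance, the general results known to us are local in the space of metrics. Schlenker [Sc] deformed the boundary metric under convexity and curvature assumptions. Anderson [An1] showed that the pair $([g^T],H)$ gives an elliptic boundary value problem, while $g^T$ does not; see [Wi] for the role of these data in Euclidean gravity. An and Huang [AH] proved that $g\mapsto([g^T],H)$ is generically a local diffeomorphism under nondegeneracy conditions. The closest global statement is two-dimensional. It is Garsia's theorem [Ga] that every closed Riemann surface embeds conformally in $\R^3$. There the conformal moduli form a finite-dimensional space, whereas for $n\ge3$ we must solve exactly for an infinite-dimensional family of data.

We do not control $H$. It is large and oscillatory in our solutions, so the theorem does not produce Poincar\'e--Einstein metrics. Some freedom in $H$ is necessary, since the Codazzi equation gives $\int_\Sigma Z(H)\,dv_{g^T}=0$ for every conformal Killing field $Z$; see [AH]. We do not know whether one can always take $u=0$.

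The Nash--Kuiper construction [Na1], [Ku] approximates $\gamma$ uniformly by induced metrics, but it loses all control of derivatives. The implicit function theorem therefore cannot remove the remaining error. Our main step, Proposition \ref{step}, removes any error that is smaller in $C^0$ than a constant \emph{depending only on $n$}. We corrugate the boundary once more, at a very high frequency $N$. Errors of frequency comparable to $N$ or higher are removed by linearized solutions that decay into the interior. These are built from the transverse-traceless projection that appears in the principal symbol of [Wa]. Errors of lower frequency are removed by modulating the amplitudes of the corrugation. Absorbing smoothed errors in a quadratic term is an idea from Nash's smooth embedding theorem [Na2], and our way of transplanting half-space operators is similar to that of [GS].

The paper is organized as follows. Section \ref{s2} fixes notation and introduces unobstructed Einstein metrics. Sections \ref{s3}--\ref{s5} construct such a metric on $M$ as a starting point. We solve the constraint equations on a simplex, then solve the Einstein equation formally along a skeleton, and then correct the formal solution. Section \ref{s6} constructs the boundary layer. Section \ref{s7} contains the corrugation argument and the proof of Theorem \ref{main}.

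\section{Geometric Setting and Linearization}\label{s2}

Fix $p>n+1$, $q=p/(p-1)$ and $\alpha=\frac12$. For a metric $g$ and a symmetric $2$-tensor $h$ put
$$(\delta h)_i=-\nabla^jh_{ij},\qquad \bar h=h-\tfrac12(\tr h)g,\qquad \beta h=\delta\bar h .$$
The map $h\mapsto\bar h$ is invertible. The adjoint of $\beta$ is $\beta^*\xi=\overline{\delta^*\xi}$, where $\delta^*$ is the symmetrized covariant derivative. We call $h$ \emph{closed} if $\beta h=0$.

Put $P(g)=\Ric(g)-\lambda g$. The Bianchi identity says that $\beta_gP(g)=0$. Let $L=\frac12\Delta_L-\lambda$, where $\Delta_L$ is the Lichnerowicz Laplacian, and let $\mathscr D=\beta\delta^*=\frac12(\nabla^*\nabla-\Ric)$. Both are elliptic. The linearization $P'$ of $P$ satisfies
\begin{equation}\label{lin}
P'h=Lh-\delta^*\beta h,\qquad \beta P'h=Th,\qquad \beta Lh=\mathscr D\beta h+Th .
\end{equation}
Here $T$ is a first order operator whose coefficients are linear in $P(g)$ and its first derivatives. In Euclidean space with $\lambda=0$ we write $P_0'h=-\frac12\Delta h-\delta^*\beta h$, where $\Delta=\sum\partial_i^2$.

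For $\xi\in\R^n\setminus0$, let $\Pi(\xi)$ be the orthogonal projection onto the trace-free symmetric matrices that annihilate $\xi$. It is nonzero because $n\geq3$, and $|\xi|^4\Pi(\xi)$ is a polynomial.

We use Korn's inequality in the following form. Let $U$ be a connected precompact Lipschitz domain with a $W^{2,p}$ metric, and let $V\subset U$ be open and non-empty. Then
\begin{equation}\label{korn}
\|\xi\|_{W^{1,q}(U)}\le C\big(\|\beta^*\xi\|_{L^q(U)}+\|\xi\|_{L^q(V)}\big).
\end{equation}
This follows from the case $V=U$ by compactness. Indeed, for a Killing field the pair $(\xi,\nabla\xi)$ solves a linear first order system, so $\xi=0$ if $\xi|_V=0$.

We call an Einstein metric on $M$ \emph{unobstructed} if every closed $f\in C^{1,\alpha}(M)$ equals $P'h$ for some $h\in W^{2,p}(M)$. No boundary condition is imposed on $h$.

\begin{lemma}\label{global}
Let $g$ be unobstructed. There is a constant $C$ such that for every $f\in C^{1,\alpha}(M)$ there is $h\in C^{3,\alpha}(M)$ with
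$$\|h\|_{C^{3,\alpha}}\le C\|f\|_{C^{1,\alpha}},\qquad \|P'h-f\|_{C^{1,\alpha}}\le C\|\beta f\|_{C^{0,\alpha}}.$$
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the space of closed $C^{1,\alpha}$ tensors. Since $T=0$, it contains $\mathcal R=P'(C^{3,\alpha})$. Consider the problem $Lh=f$ with $\beta h=0$ and $\bar h^T=0$ on $\Sigma$. It is elliptic. Indeed, for a decaying harmonic mode on the half-space $\{z\geq0\}$, the conditions $\bar h_{ab}=0$ and $\delta\bar h=0$ give first $\bar h_{za}=0$ and then $\bar h_{zz}=0$.

So, under finitely many $L^p$-continuous linear conditions on $f$, there is a solution $h\in C^{3,\alpha}$, depending continuously on $f$ as a map $L^p\to W^{2,p}$. If $f$ is closed, then by \eqref{lin} the form $\beta h$ lies in the finite-dimensional Dirichlet kernel of $\mathscr D$. Finitely many further $L^p$-continuous conditions give $\beta h=0$, and then $P'h=f$. Hence $\mathcal R$ is closed in $\mathcal Z$ for the $L^p$ topology. It is also dense, because $g$ is unobstructed. Thus $\mathcal R=\mathcal Z$.

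The map $\beta:C^{1,\alpha}\to C^{0,\alpha}$ has closed range, because $\beta\delta^*=\mathscr D$ is Fredholm under Dirichlet conditions. So $f$ is within $C\|\beta f\|_{C^{0,\alpha}}$ of $\mathcal Z$, and the open mapping theorem finishes the proof.
\end{proof}

\section{The Constraint Equations}\label{s3}

In this section and the next, $\lambda=0$. Consider a hypersurface with unit normal $\nu$ and induced metric $\gamma$, and put $\pi=A-H\gamma$. By the Gauss and Codazzi equations, the normal and tangential parts of $\overline{\Ric}(\nu,\cdot)$ are nonzero constant multiples of the two components of
$$\cC(\gamma,\pi)=\Big(R_\gamma+|\pi|^2-\tfrac1{n-1}(\tr\pi)^2,\ \operatorname{div}_\gamma\pi\Big).$$
At the Euclidean data $(e,0)$ the linearization is
$$\cC_0'(h,\pi)=\big(\partial_i\partial_j(h-(\tr h)e)_{ij},\ \partial_i\pi_{ij}\big).$$
Let $\cK$ be the space of pairs $(a,\xi)$, where $a$ is an affine function and $\xi$ is a Euclidean Killing field.

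Let $Q\subset\R^n$ be a closed $n$-simplex. A subscript $Q$ on a function space denotes its elements on $\R^n$ with support in $Q$. We combine support-preserving solution operators with quadratic charges, as in the gluing constructions of [CR], [MOT]. In Riemannian signature the energy takes both signs, so no positivity condition arises.

\begin{lemma}\label{bog}
There is a pseudodifferential operator $B$, of order $-2$ on the first component and $-1$ on the second, that preserves the property of being supported in $Q$ and satisfies $\cC_0'Bf=f$ for $f\in L^p_Q\cap\cK^\perp$.
\end{lemma}

\begin{proof}
By [CM], Bogovski\u\i's operator $\mathfrak B=(\mathfrak B^i)$ is pseudodifferential of order $-1$ and preserves support in $Q$. It satisfies $\partial_i\mathfrak B^if=f$ when $\int f=0$, and then $\int\mathfrak B^if=-\int x^if$.

If $f$ is orthogonal to the affine functions, let $h-(\tr h)e$ be the symmetric part of $\mathfrak B^i\mathfrak B^jf$. If $v$ is orthogonal to the Killing fields, put $V^{ij}=\mathfrak B^iv^j$. The skew part $V^{[ij]}$ has integral zero. Put $W^{kij}=\mathfrak B^kV^{[ij]}$. Then $\pi^{ij}=V^{(ij)}+\partial_k(W^{ikj}+W^{jki})$ is symmetric and has divergence $v$.
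\end{proof}

Let $w\in\ker\cC_0'$ be smooth and compactly supported. Define its \emph{charge} $\mathsf q(w)\in\cK^*$ by pairing the quadratic term of $\cC((e,0)+w)$ with $\cK$.

\begin{lemma}\label{charges}
There are smooth $w_1,\dots,w_m\in\ker\cC_0'$, with disjoint compact supports in the interior of $Q$, such that every element of $\cK^*$ is a linear combination of the $\mathsf q(w_i)$ with positive coefficients.
\end{lemma}

\begin{proof}
Applying the differential operator with symbol $|\xi|^4\Pi(\xi)$ to a suitable bump gives a nonzero compactly supported transverse-traceless tensor $k$. If $h$ and $\pi$ are such tensors, then $w=(h,\pi)$ lies in $\ker\cC_0'$. Its charges against the constant function and the translations are
$$E=\int|\pi|^2-\tfrac14|\nabla h|^2,\qquad J_j=-\tfrac12\int\langle\pi,\partial_jh\rangle .$$
The choices $(k,0)$, $(0,k)$ and $(k,\partial_1k)$, together with finitely many rotated copies, give vectors $(E,J)$ that positively span $\R^{1+n}$.

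Now replace $w$ by $(h,t^{-1}\pi)((x-x_0)/t)$. As $t\to0$, its charge multiplied by $t^{2-n}$ converges to the functional $(a,\xi)\mapsto Ea(x_0)+J\cdot\xi(x_0)$. An element of $\cK$ is determined by its values at $n+1$ affinely independent points. So these functionals, taken at $n+1$ such points in the interior of $Q$, positively span $\cK^*$. Positive spanning is an open condition. We may therefore separate the centres slightly and take $t$ small.
\end{proof}

\begin{proposition}\label{constraint}
There is $\varepsilon_Q>0$ with the following property. Let $b=(\gamma,\pi)$ be smooth near $Q$, with $\|\gamma-e\|_{W^{2,p}(Q)}+\|\pi\|_{W^{1,p}(Q)}<\varepsilon_Q$. Suppose that $\cC(b)$ vanishes to infinite order on $\partial Q$. Then there is $u\in C^\infty_Q$ such that the metric in $b+u$ is positive, $\cC(b+u)=0$ on $Q$, and the linearization $\cC'_{b+u}:C^\infty_Q\to C^\infty_Q$ is onto.
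\end{proposition}

\begin{proof}
We look for $u=tw(c)+Bf$, where $w(c)=\sum c_iw_i$ and $f\in L^p_Q\cap\cK^\perp$. Split $L^p_Q$ into $L^p_Q\cap\cK^\perp$ and a finite-dimensional complement in $C^\infty_Q$.

First take $b=(e,0)$. The $\cK^\perp$-component of the equation determines $f=O(t^2)$ smoothly in $(t,c)$. The remaining equation, divided by $t^2$, reads
$$\sum c_i^2\,\mathsf q(w_i)+O(t)=0 .$$
By Lemma \ref{charges}, at $t=0$ it has a solution with all $c_i>0$, and the derivative in $c$ is onto there. So for small $t\ne0$ we obtain a solution at which the derivative in $(f,c)$ is onto $L^p_Q$. Fix such a small $t$. By the implicit function theorem, a solution with the same property exists for all $b$ close to $(e,0)$ in $W^{2,p}(Q)\times W^{1,p}(Q)$.

It remains to prove smoothness. Extend $\cC(b)|_Q$ by zero to a smooth function on $\R^n$. Then on $\R^n$ we have
$$f=-\cC(b)-\mathcal N(u),\qquad \mathcal N(u)=\cC(b+u)-\cC(b)-\cC_0'u .$$
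For $t$ and $\varepsilon_Q$ small, the linearization of $\mathcal N$ has arbitrarily small norm from $W^{2,p}\times W^{1,p}$ to $L^p$ near $Q$. The commutators of $B$ with difference quotients are uniformly bounded, with the same orders as $B$. Taking difference quotients and absorbing the small term gives $f\in W^{1,p}(\R^n)$. After $k$ differentiations the terms of top order are given by the same small operator. The other terms are controlled by induction, since $p>n$. Hence $f\in C_Q^\infty$. The same argument shows that the solution of the linearized equation is smooth when its right hand side is in $C^\infty_Q$.
\end{proof}

\section{Formal Solutions}\label{s4}

\begin{lemma}\label{poly}
Write $\R^{n+1}=\R^{n+1-m}_y\times\R^m_z$. Let $r$ be a closed symmetric tensor whose components are homogeneous polynomials of degree $j$ in $z$ alone. If $m=1$ and $j=0$, assume also that $\bar r(\partial_z,\cdot)=0$. Then $r=P_0'h$, where the components of $h$ are homogeneous polynomials of degree $j+2$ in $z$ and depend linearly on $r$.
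\end{lemma}

\begin{proof}
Let $m=1$. For $j\ge1$ closedness gives $\bar r(\partial_z,\cdot)=0$. So for all $j$ we have $r_{za}=0$ and $r_{zz}=\tr r^T$. Take $h=-2z^2r^T/((j+1)(j+2))$.

Let $m\ge2$. Solve $-\frac12\Delta h_1=r$. Then $v=\beta h_1$ is harmonic. It suffices to find a harmonic $k$ with $\delta\bar k=v$, for then $h=h_1-k$ works. The operator $\partial_{z_1}$ is onto on harmonic polynomials. Indeed, the Laplacian of a primitive in $z_1$ does not depend on $z_1$, and it can be removed by a polynomial in the other $z$-variables. Let $\bar k$ have only components $\bar k_{1\mu}=\bar k_{\mu1}$, where the index $1$ refers to $z_1$. Solve first for $\bar k_{1\mu}$ with $\mu\neq1$, and then for $\bar k_{11}$.
\end{proof}

For a closed set $S$, let $\cI(S)$ be the space of smooth tensors that vanish to infinite order on $S$.

\begin{proposition}\label{formal}
Every closed $(n+1)$-manifold $Y$ has a smooth triangulation, with $n$-skeleton $S$, and a smooth metric $g$ such that:
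\begin{itemize}
\item[(a)] $\Ric(g)\in\cI(S)$;
\item[(b)] for each smooth $r$ with $\beta r\in\cI(S)$ there is a smooth $h$ with $\Ric'h-r\in\cI(S)$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Correction along one simplex.} Let $\sigma$ be a simplex of dimension at most $n$, and let $g$ be a metric with $\Ric(g)\in\cI(\partial\sigma)$. If $\dim\sigma=n$, assume also that the constraint equations hold on $\sigma$. Take Fermi coordinates $(y,z)$ and an orthonormal frame along $\sigma$.

Let $r_j(y,z)$ be the first nonzero term in the Taylor series of $\Ric(g)$ in $z$. By the Bianchi identity, it satisfies the hypothesis of Lemma \ref{poly} for each $y$. Adding the corresponding term of degree $j+2$ to $g$ removes $r_j$ and otherwise changes only terms of higher degree. The coefficients of the added term vanish to infinite order on $\partial\sigma$.

Continue in this way and sum the series by Borel's lemma. Multiply the sum by
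$$\chi\big(|z|/(c\rho_\sigma(y))\big)\,\chi(|z|/\tau),$$
where $\chi$ is a cutoff equal to $1$ near $0$ and $\rho_\sigma$ is the product of the barycentric coordinates of $\sigma$. The result is smooth, because the sum vanishes to infinite order over $\partial\sigma$. A smooth triangulation is bi-Lipschitz. So, for $c$ small, the correction vanishes to infinite order on every simplex not containing $\sigma$. The corrected metric has $\Ric\in\cI(\sigma)$.

The correction is $O(|z|^2)$. As $\tau\to0$, it therefore stays bounded in $C^2$ and tends to zero in $C^1$. If $\dim\sigma<n$, its effect on the data $(\gamma,\pi)$ of each $n$-simplex tends to zero in $W^{2,p}\times W^{1,p}$.

\emph{Proof of (a).} Start with any metric $g_0$ and any smooth triangulation. Take the edgewise subdivision of order $k$ [EG], and replace $g_0$ by $k^2g_0$. In dilated affine coordinates, each $n$-simplex of the subdivision is one of finitely many simplices $Q$, independently of $k$. As $k\to\infty$, its data become uniformly close in $C^\infty$ to $(e',0)$, with $e'$ in a compact set of constant metrics. By compactness, for large $k$ all these data satisfy the smallness hypothesis of Proposition \ref{constraint}, each for a suitable Euclidean structure.

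Correct the metric along the simplices of dimension $0,1,\dots,n-1$ in turn, with $\tau$ so small that this hypothesis is preserved. On an $n$-simplex $Q$, the constraints now vanish to infinite order on $\partial Q$. Proposition \ref{constraint} gives changes $\dot\gamma,\dot A\in C^\infty_Q$ that solve them. Realize these changes by adding $\dot\gamma+2z\dot A$ in Fermi coordinates, with the cutoff above. Then correct along $Q$. These operations do not change the jets along the other $n$-simplices. This proves (a).

\emph{Proof of (b).} By (a) and \eqref{lin}, $\beta(r-\Ric'h)\in\cI(S)$ for every smooth $h$. So the same induction removes the Taylor series of $r$ along each simplex in turn. On an $n$-simplex, the extra condition in Lemma \ref{poly} is arranged by solving the linearized constraint equations. This is possible by the last assertion of Proposition \ref{constraint}.
\end{proof}

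\section{Parametrix and Unobstructed Metrics}\label{s5}

Let $Y$, $S$, $g$ be as in Proposition \ref{formal}, with $Y$ connected, and let $\rho=\operatorname{dist}(\cdot,S)$. Shrink each $(n+1)$-simplex about its barycentre by the factor $1-t$. Let $Z_t$ be the union of the resulting closed simplices and let $\Omega_t=Y\setminus Z_t$. Then $\rho\le Ct$ on $\Omega_t$. In this section constants do not depend on $t$.

\begin{lemma}\label{approx}
Let $t$ be small and $f\in L^p(\Omega_t)$. There is $h\in W^{2,p}(Y)$ with $\|h\|_{W^{2,p}}\le Ct^{-1}\|f\|_{L^p}$ and
$$\|\Ric'h-f\|_{L^p(\Omega_t)}\le Ct\|f\|_{L^p}+Ct^{-1}\|\beta f\|_{W^{-1,p}(\Omega_t)} .$$
\end{lemma}

\begin{proof}
\emph{Step 1: extension of $f$.} There is an extension operator $W^{1,q}(Z_t)\to W^{1,q}(Y)$ of norm at most $C/t$. For $\xi\in W^{1,q}(Y)$, let $\xi'$ be the extension of $\xi|_{Z_t}$, so that $\xi-\xi'\in W_0^{1,q}(\Omega_t)$. The inequality \eqref{korn} holds on $Y$ and, uniformly in $t\le\frac14$, on each component of $Z_t$. Estimating the contributions of $\xi-\xi'$ and $\xi'$ separately gives
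$$\Big|\int_{\Omega_t}\langle f,\beta^*\xi\rangle\Big|\le \frac Ct\Big(\|\beta f\|_{W^{-1,p}}\|\beta^*\xi\|_{L^q(Y)}+\|f\|_{L^p}\big(\|\beta^*\xi\|_{L^q(Z_t)}+\|\xi\|_{L^q(Z_{1/2})}\big)\Big).$$
By the Hahn--Banach theorem there is $F\in L^p(Y)$ such that $v=\beta F$ is in $L^p$ and is supported in $Z_{1/2}$, with
\begin{equation}\label{F}
\|F\|_{L^p}+\|v\|_{L^p}\le Ct^{-1}\|f\|_{L^p},\qquad \|F-f\|_{L^p(\Omega_t)}\le Ct^{-1}\|\beta f\|_{W^{-1,p}}.
\end{equation}
Put $\kappa_0=\|F\|_{L^p}+\|v\|_{L^p}$.

\emph{Step 2: parametrix.} Let $G$ and $G_1$ be parametrices of $L$ and $\mathscr D$ on $Y$, and put $h_1=GF$. By \eqref{lin}, $\beta h_1=G_1(v-Th_1)$ up to a smoothing operator applied to $F$. The form $v$ is supported away from $S$. So on a fixed neighbourhood of $S$,
$$\Ric'h_1-F=r_1+\delta^*G_1Th_1 ,$$
where $r_1$ is smooth on $Y$ and $\|r_1\|_{C^k}\le C_k\kappa_0$ for all $k$.

Since $W^{2,p}\subset C^1$, Proposition \ref{formal}(a) gives $|Th_1|\le C_k\rho^k\kappa_0$ for all $k$. The kernel $K$ of $\delta^*G_1$ satisfies $|\nabla_x^kK(x,y)|\le C_kd(x,y)^{-n-k}$. Fix a small $c>0$. Use a smooth cutoff in $d(x,y)^2/\rho(y)^2$ to split $K$ into a part supported in $d(x,y)\ge c\rho(y)$ and a part supported in $d(x,y)\le2c\rho(y)$.

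The $x$-derivatives of the first part are bounded by negative powers of $\rho(y)$. Applied to $Th_1$, it therefore gives a smooth tensor with the same bounds as $r_1$. The second part is integrable, and $\rho(y)\le2\rho(x)$ on its support. Hence, near $S$,
$$\Ric'h_1-F=r+r_2,\qquad \|r\|_{C^k}\le C_k\kappa_0,\qquad |r_2|\le C_k\rho^k\kappa_0\quad\text{for all }k .$$
Applying $\beta$ gives $\beta r=Th_1-\beta r_2$ near $S$. Testing against bumps that concentrate at a point of $S$ shows that $\beta r\in\cI(S)$.

\emph{Step 3: the smooth remainder.} By Proposition \ref{formal}(b), the map $(h,\phi)\mapsto\Ric'h+\phi$ sends $C^\infty\times\cI(S)$ onto the Fr\'echet space $\{r\in C^\infty:\beta r\in\cI(S)\}$. By the open mapping theorem we can write $r=\Ric'h_2+\phi$ with $\|h_2\|_{C^2}+\|\phi\|_{C^2}\le C\kappa_0$. On $\Omega_t$ we have $|\phi|+|r_2|\le Ct^2\kappa_0$. By \eqref{F}, $h=h_1-h_2$ has the required properties.
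\end{proof}

\begin{proposition}\label{exact}
Let $t$ be sufficiently small and $|\lambda|\le t^4$. There is a $W^{2,p}$ metric $g_\lambda\le2g$ on $Y$ with $\Ric(g_\lambda)=\lambda g_\lambda$ on $\Omega_t$. Moreover, every $f\in L^p(\Omega_t)$ that is closed for $g_\lambda$ equals $P'_{g_\lambda}h$ on $\Omega_t$ for some $h\in W^{2,p}(Y)$.
\end{proposition}

\begin{proof}
Let $\|u\|_{W^{2,p}}\le t^2$, and let $f\in L^p(\Omega_t)$ be closed for $g+u$. Then
$$\|\beta_gf\|_{W^{-1,p}}=\|(\beta_g-\beta_{g+u})f\|_{W^{-1,p}}\le Ct^2\|f\|_{L^p}.$$
So the tensor $h$ of Lemma \ref{approx} satisfies
\begin{equation}\label{contr}
\|P'_{g+u'}h-f\|_{L^p(\Omega_t)}\le Ct\|f\|_{L^p}\qquad\text{whenever }\|u'\|_{W^{2,p}}\le t^2.
\end{equation}

Start from $u=0$. At each step apply this to $f=P(g+u)|_{\Omega_t}$, which is closed for $g+u$, and replace $u$ by $u-h$. Initially $\|f\|_{L^p}\le Ct^4$. By \eqref{contr}, each step multiplies this norm by at most $Ct$. The corrections have total norm at most $Ct^3\le t^2$, so they converge to the required metric.

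For $g+u=g_\lambda$ and closed $f$, the residual $f-P'_{g_\lambda}h$ is again closed on $\Omega_t$. Iterating \eqref{contr} proves the last assertion.
\end{proof}

We need the approximation step of the Nash--Kuiper theorem; see [Ku] and [Gro, \S2.4.9]. \emph{Let $F$ be a smooth two-sided embedding of a closed $n$-manifold into a Riemannian $(n+1)$-manifold $(W,g)$, with $F^*g<\gamma$. Then $F$ is isotopic to smooth embeddings whose induced metrics are arbitrarily close to $\gamma$ in $C^0$.} (One writes $\gamma-F^*g$ as a finite sum of small terms $a^2d\theta^2$ and adds them by successive corrugations. Each new hypersurface is a normal graph over the previous one, reparametrized by a diffeomorphism $C^1$-close to the identity. This gives the isotopy.)

\begin{proposition}\label{start}
For all $\lambda$, $\gamma$ and $\varepsilon>0$, there is an unobstructed Einstein metric $g$ on $M$ with constant $\lambda$ and $|g^T-\gamma|_\gamma<\varepsilon$.
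\end{proposition}

\begin{proof}
Let $Y$ be the double of $M$. Fix $t$ as in Proposition \ref{exact} and put $\Omega=\Omega_t$. The finitely many disjoint simplices in $Z_t$ can be moved by an isotopy into the interior of the second copy of $M$. So there is an embedding $\iota:M\to\Omega$ with $Y\setminus\iota(M)$ connected.

For small $s>0$, the metric $g'=s\,g_{s\lambda}$ is defined and has Einstein constant $\lambda$ on $\Omega$. It also satisfies $(\iota^*g')^T<\gamma$. Harmonic coordinates for $g'$ are of class $W^{3,p}$. They define a smooth structure on $\Omega$ in which $g'$ is smooth [DK]. This change of structure preserves $W^{2,p}$ tensors, and hence the last assertion of Proposition \ref{exact}.

Approximate $\iota$ in $C^1$ by an embedding that is smooth for the new structure. Then apply the Nash--Kuiper approximation and the isotopy extension theorem in $\Omega$. We obtain an embedding, still denoted $\iota$, such that $g=\iota^*g'$ is smooth and $|g^T-\gamma|_\gamma<\varepsilon$. The complement of $M'=\iota(M)$ in $Y$ is still connected.

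Let $f\in C^{1,\alpha}(M')$ be closed. For $\xi\in W_0^{1,q}(\Omega)$, extended by zero, the integral $\int_{M'}\langle f,\beta^*\xi\rangle$ depends only on $\xi|_{\partial M'}$. Apply \eqref{korn} on $Y\setminus M'$, with $V$ the interior of $Z_t$. It shows that the integral is bounded by $C\|\beta^*\xi\|_{L^q(\Omega\setminus M')}$. By the Hahn--Banach theorem, $f$ extends to a closed tensor in $L^p(\Omega)$. Proposition \ref{exact} now shows that $g$ is unobstructed.
\end{proof}

\section{The Boundary Layer}\label{s6}

Fix an unobstructed Einstein metric $g$ on $M$. For a large number $N$ put
$$\hat g=N^2g,\qquad \gamma_0=\hat g^T,\qquad z=\operatorname{dist}_{\hat g}(\cdot,\Sigma).$$
From now on $P$ is formed with the constant $\lambda/N^2$, and $P'$, $H'$, $\beta$ and all norms refer to $\hat g$. We take $H$ with respect to the inward normal. For a positive function $w$, put
$$\|u\|_{k,w}=\sup_x\,w(x)^{-1}\|u\|_{C^{k,\alpha}(B_1(x))}.$$
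On the boundary we use the unweighted norm $\|u\|_k$. The trace-free part of a tensor on $\Sigma$ with respect to $\gamma_0$ is denoted by $\tf$.

Let $\kappa\in(0,\frac14)$ and put $b=\kappa/2$ and $b'=39b/40$. \emph{Constants $C$ depend only on $n$, and constants $C_\kappa$ only on $n$ and $\kappa$.} The symbol $o(1)$ denotes a bound that tends to zero as $N\to\infty$ when all other parameters are fixed.

\subsection{The half-space}
On $\R^n_y\times[0,\infty)_z$ let $D=-i\partial_y$. Fix a smooth even function $s$ on $\R^n$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. Put $\cS_0=s(D/\kappa)$.

\begin{lemma}\label{half}
There are linear operators $B_0$, $R_0$, $\cE_0$ on the Euclidean half-space with the following properties.
\begin{itemize}
\item[(a)] $\beta B_0v=v$, and $\|B_0v\|_{1,e^{-az}}\le C_\kappa\|v\|_{0,e^{-az}}$ for $a=b$ and $a=b-b'$. If $v=0$ for $z\ge z_0$, then $B_0v=0$ for $z\geq z_0+1$.
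\item[(b)] $P_0'R_0f=f-B_0\beta f$, and $\|R_0f\|_{3,e^{-b'z}}\le C_\kappa\|f\|_{1,e^{-bz}}$.
\item[(c)] Let $\psi$ be a symmetric tensor and $m$ a function on $\R^n$. Then $h=\cE_0(\psi,m)$ satisfies $\|h\|_{3,e^{-bz}}\le C_\kappa(\|\psi\|_3+\|m\|_2)$ and
$$P_0'h=0,\qquad \tf h^T=\tf(1-\cS_0)\psi,\qquad H'h=(1-\cS_0)m .$$
\end{itemize}
\end{lemma}

\begin{proof}
For a one-form $w$ that decays exponentially in $z$, define $k=I(w)$ by
$$\bar k_{ab}=0,\qquad \bar k_{za}=\int_z^\infty w_a,\qquad \bar k_{zz}=\int_z^\infty\big(w_z+\partial_a\bar k_{za}\big).$$
Then $\beta I(w)=w$.

(a) Extend the components of $v$ evenly in $z$. Let $\Phi$ be a fundamental solution of $-\frac12\Delta$, cut off to the unit ball. Then $\beta\delta^*(\Phi*v)=v-\vartheta*v$, where $\vartheta$ is smooth and supported in the unit ball. Put $B_0v=\delta^*(\Phi*v)+I(\vartheta*v)$. The first term is controlled by the Schauder estimate. In the second, all derivatives of $\vartheta*v$ are controlled.

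(b) Replacing $f$ by $f-B_0\beta f$, we may assume that $f$ is closed. Choose $b'<b_1<b_2<b$, and a smooth function $s_1(\xi)$ equal to $1$ for $|\xi|\le b_1$ and to $0$ for $|\xi|\ge b_2$. Put
\begin{align*}
h_1&=-2\int_z^\infty\frac{\sinh((z'-z)|D|)}{|D|}\,s_1(D)f(z')\,dz',\\
h_2&=\int_0^\infty\frac{e^{-|z-z'||D|}-e^{-(z+z')|D|}}{|D|}\,(1-s_1(D))f(z')\,dz' .
\end{align*}
Then $-\frac12\Delta(h_1+h_2)=f$, and $h_2=0$ at $z=0$. The convolution kernel in the first integral has $L^1$ norm at most $C_\kappa e^{b_3(z'-z)}$ for some $b_3<b$. The kernel in the second has $L^1$ norm at most $C_\kappa e^{-b'|z-z'|}$. These bounds and the Schauder estimates give the required bound for $h_1$ and $h_2$.

The first integral operator commutes with $\beta$, so $\beta h_1=0$. The form $w=\beta h_2$ is bounded and harmonic, and its tangential Fourier transform is supported in $|\xi|\ge b_1$. On such functions $\int_z^\infty$ acts as $|D|^{-1}$. So $I(w)$ is the harmonic extension of a multiplier of order $-1$ applied to $w|_{z=0}\in C^{2,\alpha}$. It therefore satisfies the same bound as $h_2$. Put $R_0f=h_1+h_2-I(w)$. Then $\beta R_0f=0$ and $P'_0R_0f=f$.

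(c) Put $\psi_1=(1-\cS_0)\psi$. In the trace-free matrices, the range of $\Pi(\xi)$ is the orthogonal complement of the range of the injective symbol of $\tf\delta^*$. So
$$\tf\psi_1=\Pi(D)\psi_1+\tf\delta^*w,$$
where the one-form $w$ on $\R^n$ is a multiplier of order $-1$ applied to $\psi_1$. Put $\phi=2|D|^{-2}(1-\cS_0)m$. Let $\chi_0(z)$ be supported in $[0,1)$ and equal to $1$ near $0$. Define
$$\cE_0(\psi,m)=e^{-z|D|}\Pi(D)\psi_1+\delta^*\big(\chi_0(z)(w+\phi\,dz)\big).$$
The first term is harmonic, trace-free and divergence-free. The second is pure gauge. So both are annihilated by $P_0'$. The boundary identities follow from $H'h=\frac12\partial_z\tr h^T-\partial_ah_{za}$. All multipliers are supported in $|\xi|\ge\kappa=2b$, which gives the H\"older bounds and the decay.
\end{proof}

\subsection{Transplanting to $M$}
Choose a maximal $N^{1/2}$-separated set in $(\Sigma,\gamma_0)$. Take normal coordinates on the balls of radius $4N^{1/2}$ about its points. For large $N$, each chart meets at most $C$ others. Choose $\zeta_i$ with $\sum\zeta_i^2=1$, and $\tilde\zeta_i$ equal to $1$ on the support of $\zeta_i$. They can be taken supported in the charts, with all derivatives $O(N^{-1/2})$.

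Define $z_1$ by $e^{-bz_1}=N^{-10}$. Over a chart, and for $z\le 3z_1$, the metric $\hat g$ differs from the Euclidean metric by $O(N^{-1/2})$ in every $C^k$. Given a Euclidean operator $X_0$, put
$$X_0^\sharp=\sum_i\tilde\zeta_iX_0\zeta_i^2 .$$
By bounded overlap, $X_0^\sharp$ has the bounds of $X_0$ up to a factor $C$. The identities of Lemma \ref{half} hold for the transplanted operators up to errors $O(N^{-1/2})$ in the corresponding weighted norms. These errors come from the coefficients of $\hat g$ and from derivatives of the cutoffs.

Let $\chi$ be a cutoff equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\cS=\cS_0^\sharp$ and $\cE=\chi(z-2z_1)\cE_0^\sharp$. We use the weights
$$\omega=e^{-bz}+N^{-10},\qquad \omega'=e^{-b'z}+N^{-5}.$$
Note that $\omega'^2\le2\omega$. For $h=\cE(\psi,m)$ we obtain
\begin{equation}\label{E}
\begin{gathered}
\|h\|_{3,\omega'}\le C_\kappa(\|\psi\|_3+\|m\|_2),\\
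\|P'h\|_{1,\omega}+\|\tf h^T-\tf(1-\cS)\psi\|_3+\|H'h-(1-\cS)m\|_2\le o(1)(\|\psi\|_3+\|m\|_2).
\end{gathered}
\end{equation}
The operator $\cS$ is smoothing. The kernel of $\cS_0$ has $L^1$ norm at most $C$, and its derivatives of orders $1$ to $7$ have $L^1$ norm at most $C\kappa$. So for large $N$,
\begin{equation}\label{S}
\|\cS\psi\|_{C^7}\le C\|\psi\|_{C^0},\qquad \|\nabla\cS\psi\|_{C^6}\le C\kappa\|\psi\|_{C^0}.
\end{equation}

\begin{lemma}\label{interior}
For large $N$ and every $f\in C^{1,\alpha}(M)$ there is $h\in C^{3,\alpha}(M)$ with
$$\|h\|_{3,\omega'}\le C_\kappa\|f\|_{1,\omega},\qquad \|P'h-f\|_{1,\omega}\le C_\kappa\|\beta f\|_{0,\omega\omega'}+o(1)\|f\|_{1,\omega}.$$
\end{lemma}

\begin{proof}
Normalize $\|f\|_{1,\omega}=1$ and put $d=\|\beta f\|_{0,\omega\omega'}$. We split $f$ into two nearly closed parts. The first decays exponentially, and the second is small enough for Lemma \ref{global}.

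Put $\chi_1=\chi(z-z_1)$ and $w=\beta(\chi_1f)-\chi_1\beta f$. Then $w$ is supported in $z_1\le z\le z_1+1$ and has size at most $C_\kappa N^{-10}$. We have $\beta B_0^\sharp=1+O(N^{-1/2})$ for the weight $e^{-(b-b')z}$. A Neumann series with a fixed finite number of terms therefore gives a tensor $k$, supported in $z\le z_1+C$, with
$$\beta k=w+O(N^{-20})\ \text{ in }C^{0,\alpha},\qquad \|k\|_{C^{1,\alpha}(B_1(x))}\le C_\kappa N^{-10}e^{(b-b')(z_1-z(x))}.$$
The last bound is at most $C_\kappa e^{-bz}$ on the support of $k$. It is also at most $C_\kappa N^{-39/4}$, since $e^{(b-b')z_1}=N^{1/4}$.

Put $f_1=\chi_1f-k$ and $f_2=(1-\chi_1)f+k$, so that $f=f_1+f_2$. Then
\begin{align*}
\|f_1\|_{1,e^{-bz}}&\le C_\kappa,& \|\beta f_1\|_{0,e^{-bz}}&\le C_\kappa d+o(1),\\
\|f_2\|_{1,1}&\le C_\kappa N^{-39/4},& \|\beta f_2\|_{0,1}&\le C_\kappa N^{-15}d+O(N^{-20}).
\end{align*}

Let $h_1=\chi(z-2z_1)R_0^\sharp f_1$. Then $\|h_1\|_{3,e^{-b'z}}\le C_\kappa$. By Lemma \ref{half}(a) and (b), the local $C^{1,\alpha}$ norm of $P'h_1-f_1$ is at most
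$$(C_\kappa d+o(1))e^{-bz}+O(N^{-1/2})e^{-b'z}+O(e^{-2b'z_1}).$$
Considering $z\le z_1$ and $z\ge z_1$ separately gives $e^{-b'z}\le N^{1/4}\omega$. Also $e^{-2b'z_1}=N^{-39/2}$. So the last two terms are $o(1)\omega$.

Finally, apply Lemma \ref{global} to $f_2$. Passing between the norms of $g$ and $\hat g$ costs a factor $O(N^{3+\alpha})$, which is at most $N^4$ for large $N$. We obtain $h_2$ with $\|h_2\|_{3,1}\le N^{-5}$ and $\|P'h_2-f_2\|_{1,1}\le o(1)(d+1)N^{-10}$. Take $h=h_1+h_2$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s7}

\subsection{Corrugation}
We keep the notation of Section \ref{s6}. Choose unit covectors $e_a$ on $\R^n$ such that the tensors $e_a\otimes e_a$ form a basis of the symmetric matrices and $e=\sum c_ae_a\otimes e_a$ with all $c_a>0$. To find them, take any basis consisting of squares and apply a linear change of variables that turns their sum into $e$. Let $\ell_a$ be the dual basis.

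To each pair $I=(i,a)$ assign an integer $0\le k_I\le C$, such that distinct pairs whose charts meet receive distinct integers. In the $i$-th chart put $\theta_I=3^{k_I}e_a(y)$. Let $\eta>0$ be small. For a symmetric tensor $\psi$ on $\Sigma$ with $\|\psi\|_3\le c_0\eta^2$, define
\begin{equation}\label{phi}
\varphi(\psi)=\sqrt2\sum_{I=(i,a)}3^{-k_I}\zeta_i\,\big(\eta^2c_a+\ell_a(\cS\psi)\big)^{1/2}\sin\theta_I .
\end{equation}
Here $\cS\psi$ is written in the $i$-th chart. The constant $c_0=c_0(n)>0$ is chosen so that each radicand is at least $\eta^2c_a/2$. The function $\varphi(\psi)$ is smooth. Put
$$\mathcal O(\psi)=d\varphi\otimes d\varphi-\eta^2\gamma_0-\cS\psi .$$

\begin{lemma}\label{corr}
For large $N$, the following hold on the ball $\|\psi\|_3\le c_0\eta^2$.
\begin{itemize}
\item[(a)] $\|\varphi\|_{4}\le C\eta$, and $\psi\mapsto\varphi$ has Lipschitz constant at most $C/\eta$ in this norm.
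\item[(b)] $\|\mathcal O\|_3\le C\eta^2$, and $\mathcal O$ has Lipschitz constant at most $C$.
\item[(c)] $\|\cS\mathcal O\|_3\le C\kappa\eta^2$, and $\cS\mathcal O$ has Lipschitz constant at most $C\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from \eqref{S}. Let $A_I=\zeta_i(\eta^2c_a+\ell_a(\cS\psi))^{1/2}$. By \eqref{S}, $\nabla A_I$ has size at most $C\kappa\eta$ and Lipschitz constant at most $C\kappa/\eta$ in $\psi$. So, up to terms that already satisfy the bounds in (c),
$$d\varphi\otimes d\varphi=2\sum_{I,J}A_IA_J\cos\theta_I\cos\theta_J\;e_I\otimes e_J ,$$
where $e_I=3^{-k_I}d\theta_I$. The non-oscillating part of this sum is
$$\sum_IA_I^2\,e_I\otimes e_I=\eta^2\gamma_0+\cS\psi+o(1).$$

Every other term is a product of $A_IA_J\,e_I\otimes e_J$ and $\cos\Theta$, where $\Theta=\theta_I+\theta_J$, or $\Theta=\theta_I-\theta_J$ with $I\ne J$. By the choice of the $k_I$, we have $|\nabla\Theta|\ge1$. The higher derivatives of $\Theta$ are $o(1)$. Apply $\cS$ to such a term and integrate by parts once. The derivative falls on the amplitude, on a cutoff, or on the kernel of $\cS_0$. In each case we gain a factor $C\kappa$. The same argument applies to the derivative with respect to $\psi$. This proves (c).
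\end{proof}

Choose $C_0=C_0(n)$ with $\varphi+C_0\eta\geq0$. In Fermi coordinates put
$$\Psi(y,z)=\big(y,\ z+\chi_0(z)(\varphi(y)+C_0\eta)\big),$$
and extend $\Psi$ by the identity. For small $\eta$ it embeds $M$ into itself. The metric $g_\psi=\Psi^*\hat g$ is smooth and satisfies $P(g_\psi)=0$. It equals $\hat g$ for $z\ge1$. By Lemma \ref{corr},
\begin{equation}\label{gpsi}
\|g_\psi-\hat g\|_{3,\omega'}\le C\eta,\qquad \|g_{\psi}-g_{\psi'}\|_{3,\omega'}\le C\eta^{-1}\|\psi-\psi'\|_3 .
\end{equation}
The level sets of $z$ have second fundamental form $O(1/N)$. Hence
\begin{equation}\label{induced}
g_\psi^T=(1+\eta^2)\gamma_0+\cS\psi+\mathcal O(\psi)+o(1),
\end{equation}
where the last term has size and Lipschitz constant $o(1)$.

\subsection{Exact correction of the conformal class}

\begin{proposition}\label{step}
There are positive constants $\kappa$, $\eta_0$, $C_1$, depending only on $n$, with the following property. Let $g$ be an unobstructed Einstein metric on $M$, let $0<\eta<\eta_0$, and let $\gamma$ be a smooth metric on $\Sigma$ with $|\gamma-g^T|_{g^T}\le\kappa\eta^2$. Then there is a $C^{3,\alpha}$ metric $g'$ on $M$ with $\Ric(g')=\lambda g'$ such that $g'^T$ is conformal to $\gamma$, $|g'^T-\gamma|_\gamma\le C_1\eta^2$, and $H(g')$ is smooth.
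\end{proposition}

\begin{proof}
We choose first $\kappa$, then $\eta_0$, and finally $N$. Only $N$ depends on $g$, $\gamma$ and $\eta$. We rescale as in Section \ref{s6} and write $\gamma$ for $N^2\gamma$. For large $N$ we then have $\|\gamma-\gamma_0\|_3\le C\kappa\eta^2$. With traces taken with respect to $\gamma_0$, put
$$\varpi(k)=k-\frac{\tr k}{\tr\gamma}\,\gamma .$$
The tensor $\varpi(k)$ is trace-free, and it vanishes exactly when $k$ is a multiple of $\gamma$. Moreover,
\begin{equation}\label{varpi}
\|\varpi(k)-\tf k\|_3\le C\kappa\eta^2\|k\|_3 .
\end{equation}

The unknowns are a tensor $\psi$ on $\Sigma$, a tensor $h$ on $M$, and a function $\mu$ on $\Sigma$. Put $g'=g_\psi+h$ and define the residuals
$$r_1=P(g'),\qquad r_2=\varpi(g'^T),\qquad r_3=H(g')-H(g_\psi)-\cS\mu .$$
We will make all three vanish. The third equation serves only to make $H(g')$ smooth. We measure the residuals by
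$$\|r\|=\Lambda\|r_1\|_{1,\omega}+\|r_2\|_3+\|r_3\|_2,$$
where $\Lambda=\Lambda(n,\kappa)\geq1$ is fixed below. Throughout the iteration we will have
\begin{equation}\label{ball}
\|\psi\|_3\le c_0\eta^2,\qquad \|h\|_{3,\omega'}\le \eta^{3/2}.
\end{equation}
We will in fact obtain $\|h\|_{3,\omega'}\le C_\kappa\eta^2$.

\emph{The first approximation.} Take $\psi=0$, $\mu=0$ and $h=\cE(-\mathcal O(0),0)$. Then $\|h\|_{3,\omega'}\le C_\kappa\eta^2$. Since $P(g_\psi)=0$, it follows from \eqref{E} and \eqref{gpsi} that $r_1$ and $r_3$ have norm at most $C_\kappa\eta^3+o(1)$. By \eqref{E} and \eqref{induced},
$$\tf g'^T=\tf\cS\mathcal O(0)+o(1).$$
Lemma \ref{corr}(c) and \eqref{varpi} now give, for small $\eta$ and large $N$,
\begin{equation}\label{initial}
\|r\|\le C\kappa\eta^2 .
\end{equation}

\emph{One step of the iteration.} Let $h_1$ be given by Lemma \ref{interior} for $f=-r_1$. Put
$$\dot\psi=-r_2-\varpi(h_1^T),\qquad m=-r_3-H'h_1 .$$
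Fix $\Lambda$ so large that $\|\dot\psi\|_3+\|m\|_2\le\|r\|$. Define the new unknowns by
$$\psi_+=\psi+\dot\psi,\qquad \mu_+=\mu-m,\qquad h_+=h+h_1+\cE(\dot\psi-\dot{\mathcal O},m),$$
where $\dot{\mathcal O}=\mathcal O(\psi_+)-\mathcal O(\psi)$. Then $\dot h=h_+-h$ satisfies $\|\dot h\|_{3,\omega'}\le C_\kappa\|r\|$. Assuming \eqref{ball} before and after the step, we estimate the new residuals $r_j^+$.

By the Bianchi identity, $\beta r_1=(\beta_{\hat g}-\beta_{g'})r_1$. Hence $\|\beta r_1\|_{0,\omega\omega'}\le C\eta\|r_1\|_{1,\omega}$. Lemma \ref{interior} and \eqref{E} give
$$\|r_1+P'\dot h\|_{1,\omega}\le(C_\kappa\eta+o(1))\|r\| .$$
Since $P(g_\psi)=0$ for every $\psi$, and $\omega'^2\le2\omega$, we also have
\begin{align*}
\|r_1^+-r_1-P'\dot h\|_{1,\omega}&\le C\eta\|\dot h\|_{3,\omega'}+C\|g_{\psi_+}-g_\psi\|_{3,\omega'}\|h\|_{3,\omega'}\\
&\le C_\kappa\eta^{1/2}\|r\| .
\end{align*}
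So $\|r_1^+\|_{1,\omega}\le(C_\kappa\eta^{1/2}+o(1))\|r\|$.

In the same way, up to an error of norm at most $(C_\kappa\eta^{1/2}+o(1))\|r\|$,
$$r_3^+=r_3+H'h_1+(1-\cS)m+\cS m=0 .$$

Finally, we use \eqref{E}, \eqref{induced} and \eqref{varpi}. Up to an error of the same size,
$$r_2^+=r_2+\varpi(h_1^T)+\tf\big(\cS\dot\psi+\dot{\mathcal O}+(1-\cS)(\dot\psi-\dot{\mathcal O})\big)=\tf\cS\dot{\mathcal O},$$
because $\dot\psi$ is trace-free. By Lemma \ref{corr}(c), this has norm at most $C\kappa\|r\|$. Altogether,
\begin{equation}\label{gain}
\|r^+\|\le\big(C\kappa+C_\kappa\eta^{1/2}+o(1)\big)\|r\| .
\end{equation}

\emph{Convergence.} The constants $C$ in \eqref{initial} and \eqref{gain} do not depend on $\kappa$. Choose $\kappa$ so small that $C\kappa\le\min(\frac14,\frac12c_0)$ for both of them. Then choose $\eta_0$ small and $N$ large, so that the factor in \eqref{gain} is at most $\frac12$.

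By induction, the increments of $\psi$ have total norm at most $2C\kappa\eta^2\le c_0\eta^2$. The tensor $h$ stays of norm at most $C_\kappa\eta^2$. For small $\eta_0$ this justifies \eqref{ball} at every step. So the iteration converges, and the residuals vanish in the limit.

The limit $g'$ is Einstein and $g'^T$ is conformal to $\gamma$. The function $H(g')=H(g_\psi)+\cS\mu$ is smooth. By \eqref{induced}, $|g'^T-\gamma|\le C_\kappa\eta^2$. Rescaling by $N^{-2}$ finishes the proof.
\end{proof}

\subsection{Regularity}
The following is the usual regularity statement for the boundary data of [An1]. We include the argument, which uses the boundary harmonic coordinates of [AKKLT].

\begin{lemma}\label{reg}
Let $g$ be a $C^{3,\alpha}$ metric on $M$ with $\Ric(g)=\lambda g$. Suppose that $H$ is smooth and that $g^T=e^{2u}\gamma$ with $\gamma$ smooth. Then $u$ is smooth, and there is a $C^1$ diffeomorphism of $M$, equal to the identity on $\Sigma$, that pulls $g$ back to a smooth metric.
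\end{lemma}

\begin{proof}
Near a boundary point choose harmonic coordinates $x^0,\dots,x^n$, with $x^0=0$ on $\Sigma$ and $x^1,\dots,x^n$ restricting to smooth coordinates on $\Sigma$. They are of class $C^{4,\alpha}$, so $g$ is $C^{3,\alpha}$ in these coordinates.

Suppose that $g\in C^{k,\alpha}$ with $k\ge3$. The Gauss equation $R_{g^T}=(n-1)\lambda+H^2-|A|^2$ gives $R_{g^T}\in C^{k-1,\alpha}$. The conformal transformation law of scalar curvature then gives $u\in C^{k+1,\alpha}$. So the tangential components $g_{ab}$ have $C^{k+1,\alpha}$ boundary values.

Harmonicity of the coordinates gives the Neumann conditions
$$\nu(g^{00})=-2Hg^{00},\qquad \nu(g^{0a})=-Hg^{0a}-\sqrt{g^{00}}\,\Delta_{g^T}x^a+\frac{g^{a\mu}\partial_\mu g^{00}}{2\sqrt{g^{00}}},$$
where $\nu$ is the inward unit normal and $\Delta_{g^T}$ is the trace of the Hessian on $\Sigma$. In the interior, the Einstein equation shows that the Laplacian of each component of $g$ or $g^{-1}$ is in $C^{k-1,\alpha}$. Apply the Schauder estimates to $g_{ab}$, then to $g^{00}$, and then to $g^{0a}$. This gives $g\in C^{k+1,\alpha}$.

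By induction, $g$ is smooth in harmonic coordinates and $u$ is smooth. These charts, with the interior harmonic charts, define a smooth structure on $M$. It is $C^1$-compatible with the given one and induces the given structure on $\Sigma$. Smoothing the identity map relative to $\Sigma$ gives the required diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\kappa$, $\eta_0$, $C_1$ be the constants of Proposition \ref{step}. Choose $\eta<\eta_0$ so small that $|e^{2u}\gamma-\gamma|_\gamma\le C_1\eta^2$ implies $|u|<\varepsilon$. By Proposition \ref{start}, there is an unobstructed Einstein metric on $M$, with constant $\lambda$, whose induced metric satisfies the hypothesis of Proposition \ref{step} for this $\eta$. That proposition gives a $C^{3,\alpha}$ Einstein metric with smooth mean curvature and induced metric $e^{2u}\gamma$, where $|u|<\varepsilon$. By Lemma \ref{reg}, it becomes smooth after a diffeomorphism that fixes $\Sigma$ pointwise.
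\end{proof}

The corollary follows, because every null-cobordism can be made connected by taking connected sums, and every closed three-manifold is a boundary.

\end{document}
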